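\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Can}{\mathfrak C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\norm}[1]{\lVert#1\rVert}

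\title[W*-superrigid R\"over--Nekrashevych and Houghton-like groups]{W*-superrigid Simple Groups and Houghton-like Groups from Self-similarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finitely presented infinite simple groups that are W*-superrigid: any isomorphism between the von Neumann algebra of such a group and that of an arbitrary countable group comes from an isomorphism of the groups. They are the commutator subgroups of R\"over--Nekrashevych groups $V_d(G)$, for a class of self-similar groups $G$ with property (T) that includes explicit affine groups. We then embed $V_d(G)$ into $\sym(\N)$ so that its shift-similar closure, and every Houghton-like group over that closure, is also W*-superrigid. All of these factors are prime and have trivial fundamental group. In particular, this answers the question of Bashwinger and DeBonis of whether shift-similar and Houghton-like groups can yield prime factors. The main step is a counting argument that turns self-similarity into a lower bound on Fourier coefficients.
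\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsubsection*{\textbf{R\"over--Nekrashevych and Houghton-like Groups}}

A self-similar group $G$ of automorphisms of the rooted $d$-ary tree can be combined with the Higman--Thompson group $V_d$ to form the R\"over--Nekrashevych group $V_d(G)$ \cite{Sco84,Rov99,Nek04}. This is one of the main sources of finitely presented simple groups. Mallery and Zaremsky \cite{MZ} found a parallel construction for permutations of $\N$, in which a shift-similar group $G$ is combined with the Houghton group $H_n$ to form the Houghton-like group $H_n(G)$.

Work on the von Neumann algebras of Thompson-like groups has concentrated on central sequences and tensor decompositions. For example, $L(F)$ is McDuff \cite{Jol98}, as are many factors coming from cloning systems \cite{BZ23}, while $L(T_d)$ and $L(V_d)$ are prime \cite{SDK}. Bashwinger and DeBonis \cite{BD26} recently took up shift-similar and Houghton-like groups. They obtained property Gamma from amenability of a near action, and they used property (T) subgroups to build examples that are not inner amenable. They asked which rigidity phenomena can occur in the absence of property Gamma, and in particular whether $L(G)$ and $L(H_n(G))$ can be prime. We show that in both constructions the factor can determine the group completely.

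\subsubsection*{\textbf{W*-Superrigidity}}

We call a countable ICC group $\Gamma$ \emph{W*-superrigid} if for every countable group $\Lambda$ and every $*$-isomorphism $\Theta:L(\Gamma)\to L(\Lambda)$, there are a group isomorphism $\delta:\Gamma\to\Lambda$, a character $\chi:\Gamma\to\T$ and a unitary $W\in L(\Lambda)$ such that
\[
\Theta(u_\gamma)=\chi(\gamma)\,W^*\lambda_{\delta(\gamma)}W\qquad\text{for all }\gamma\in\Gamma .
\]
Here $u_\gamma$ and $\lambda_s$ are the canonical unitaries of the two algebras.

The first such groups were generalized wreath products found by Ioana, Popa and Vaes \cite{IPV13}. Later examples include left-right wreath products \cite{BV14}, amalgams and HNN extensions \cite{CI18,CDD23}, and wreath-like products with property (T) \cite{CIOS23}. A recent preprint \cite{OAI26} describes the bifinite correspondences between the factors of property (T) lattices over local fields of characteristic zero and arbitrary ICC group factors. Property (T) alone does not imply W*-superrigidity, as is now known (see \cite{Zho26}). The groups in these works have many normal subgroups. We know of no simple W*-superrigid group in the literature, and of no Thompson-like one.

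Our results apply to self-similar groups that we call \emph{admissible} (Definition \ref{def:admissible}). These have property (T), are extensions of weakly amenable bi-exact groups by amenable ones, and satisfy three non-degeneracy conditions on the action.

\begin{introthm}[Theorem \ref{thm:main}]\label{A}
If $G$ is an admissible self-similar group, then every finite-index subgroup of $V_d(G)$ is W*-superrigid.
\end{introthm}

For instance, let $Q$ be the group of points of $\mathrm{Sp}(2,1)$ over the integral quaternions. Then $\Z^{12}\rtimes Q$ is admissible for its affine action on $\Z_2^{12}$ (Example \ref{ex:Sp}). The commutator subgroup of $V_{4096}(\Z^{12}\rtimes Q)$ gives the following.

\begin{introcor}\label{B}
There is an infinite simple W*-superrigid group that is finitely presented, and even of type $F_\infty$.
\end{introcor}

\subsubsection*{\textbf{Shift-Similar Closures and Prime Factors}}

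The properties of a shift-similar closure depend on how the group is placed in $\sym(\N)$ \cite{BD26}. For a suitable placement, the rigidity in Theorem \ref{A} passes to the closure.

\begin{introthm}[Theorem \ref{thm:main}]\label{C}
Let $G$ be admissible. Then $V=V_d(G)$ has an embedding into $\sym(\N)$ such that the shift-similar closure $\overline V$ and all the Houghton-like groups $H_n(\overline V)$, $n\ge1$, are W*-superrigid.
\end{introthm}

We prove both theorems for finite direct products of these groups. This yields the next result, which answers the primeness question from \cite{BD26}.

\begin{introthm}[Theorem \ref{thm:prime}]\label{D}
If $\Gamma$ is any of the groups in Theorems \ref{A} and \ref{C}, then $L(\Gamma)$ is prime, has trivial fundamental group, and does not have property Gamma.
\end{introthm}

\subsubsection*{\textbf{Self-similarity and Fourier Coefficients}}

As in \cite{Ioa11,IPV13}, we study the comultiplication $\Delta$ attached to a decomposition $L(\Gamma)=L(\Lambda)$, and we look for a uniform lower bound on the largest Fourier coefficient of $\Delta(u_g)$. The new ingredient is the way this bound is obtained.

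Property (T) confines most of the Fourier mass of $\Delta(u_g)$, for $g\in G$, to translates of products of at most $n_0$ copies of $G$. An element of such a product has only $n_0$ degrees of freedom, since it is determined on each of $n_0$ regions by its behavior near any one point. On the other hand, self-similarity writes $g$ as a product of its $d^k$ sections at level $k$, for arbitrarily large $k$. Bi-exactness forces the images of these sections into disjoint regions, so each section whose Fourier coefficients spread out uses up one degree of freedom. Hence almost none of them spread out. The sections all play the same role, and an averaging argument shows that none do. Diagonal subgroups of direct products were used earlier to recognize group elements by Chifan and Ioana \cite{CI18}. Here self-similarity provides such diagonals at every scale.

\subsection*{Structure of the Paper}
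Section \ref{sec:vN} collects the von Neumann algebraic tools. Section \ref{sec:groups} introduces the groups and locates the property (T) subalgebras of their factors. Section \ref{sec:count} contains the counting argument. In Section \ref{sec:main} we prove Theorems \ref{A}, \ref{C} and \ref{D} and Corollary \ref{B}.

\section{Background on von Neumann Algebras}\label{sec:vN}

Groups are countable, except for ultrapowers and full permutation groups. Let $x$ be a matrix over $L(\Sigma)$. We write $\hat x(\gamma)$ for its Fourier coefficient at $\gamma\in\Sigma$, which is a scalar matrix. For $S\subseteq\Sigma$, we write $P_Sx$ for the entrywise orthogonal projection of $x$ onto $\ell^2(S)$. The number $\norm x_2^2$ is the sum of the squared $2$-norms of the entries.

\subsection{Kazhdan Representations}

We use Popa's intertwining theory in the following form.

\begin{definition}
A \emph{Kazhdan representation over $\Sigma$} is a homomorphism $\psi:K\to\cU(pM_r(L(\Sigma))p)$, where $K$ has property (T) and $p$ is a non-zero projection, called the unit of $\psi$. For $\Sigma'\le\Sigma$, we write $\psi\prec\Sigma'$ if there are a Kazhdan representation $\psi'$ of $K$ over $\Sigma'$, with unit $p'$, and a non-zero matrix $v=pvp'$ over $L(\Sigma)$ such that
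\[
\psi(g)v=v\psi'(g)\qquad\text{for all }g\in K.
\]
We say that $\Sigma$ \emph{reduces to} a family $\cF$ of subgroups if every Kazhdan representation $\psi$ over $\Sigma$ satisfies $\psi\prec\Sigma'$ for some $\Sigma'\in\cF$.
\end{definition}

By polar decomposition, $v$ can be taken to be a partial isometry. Note that $vv^*$ commutes with $\psi(K)$.

\begin{theorem}[\cite{Pop06}; see {\cite[Section 2.1]{IPV13}}]\label{thm:popa}
The relation $\psi\prec\Sigma'$ is equivalent to $\psi(K)''\prec M_r(L(\Sigma'))$ in the sense of Popa. It fails for every $\Sigma'$ in a countable family $\cF$ if and only if there are $g_n\in K$ with
\[
\norm{P_{\gamma\Sigma'\gamma'}\,\psi(g_n)}_2\to0\qquad\text{for all }\gamma,\gamma'\in\Sigma\text{ and }\Sigma'\in\cF .
\]
\end{theorem}

In particular, if $\Sigma$ reduces to $\cF$, we may replace members of $\cF$ by conjugates, by larger subgroups, or by finite-index subgroups.

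\begin{lemma}\label{lem:decomp}
Suppose $\Sigma$ reduces to $\cF$.
\begin{enumerate}
\item Let $\psi$ be a Kazhdan representation over $\Sigma$ with unit $p$. There are countably many Kazhdan representations $\psi_b$ over members of $\cF$, and partial isometries $v_b$, such that $\psi(g)v_b=v_b\psi_b(g)$ and $\sum_bv_bv_b^*=p$.
\item If every member of $\cF$ reduces to its subgroups belonging to a family $\cF'$, then $\Sigma$ reduces to $\cF'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal family for which the projections $v_bv_b^*$ are non-zero and orthogonal. If $q=p-\sum_bv_bv_b^*$ were non-zero, we could enlarge the family by applying the hypothesis to $\psi(\cdot)q$. This proves (1). For (2), let $v$ intertwine $\psi$ with a representation $\psi'$ over a member of $\cF$, and apply (1) to $\psi'$ to get matrices $v_b'$. Since $v=v\sum_b v_b'v_b'^*$, some $vv'_b$ is non-zero.
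\end{proof}

The next lemma is the standard use of property (T) from \cite{CJ85}.

\begin{lemma}\label{lem:cnd}
Let $\ell$ be a conditionally negative definite function on $\Sigma$ with $\ell(e)=0$. Suppose each set $\{\ell\le R\}$ is covered by finitely many left cosets of a member of $\cF$. Then $\Sigma$ reduces to $\cF$. In particular, $\Sigma$ reduces to any normal subgroup with amenable quotient.
\end{lemma}
\begin{proof}
The function $f_t(g)=\sum_\gamma e^{-t\ell(\gamma)}\norm{\widehat{\psi(g)}(\gamma)}_2^2$ is positive definite on $K$. Indeed, it is a coefficient of the conjugation action of $\psi(K)$ on the bimodule of the completely positive multiplier $e^{-t\ell}$. As $t\to0$, it tends to $\norm p_2^2$ pointwise, and hence uniformly by property (T). Since
\[
f_t(g)\le\norm{P_{\{\ell\le R\}}\psi(g)}_2^2+e^{-tR}\norm p_2^2,
\]
there is an $R$ for which $\norm{P_{\{\ell\le R\}}\psi(g)}_2$ is bounded below on $K$. Now apply Theorem \ref{thm:popa}. The last claim follows because an amenable group has a proper conditionally negative definite function.
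\end{proof}

Two sets are \emph{commensurate} if their symmetric difference is finite. The following lemma, which is essential only for Theorem \ref{C}, is an instance of Popa's malleability argument \cite{Pop06}.

\begin{lemma}\label{lem:comm}
Let $\Sigma$ act on a countable set $I$, and let $Z\subseteq I$ be commensurate with all of its translates. Then $\Sigma$ reduces to the family consisting of the stabilizers of points of $I$ and the stabilizers of sets commensurate with $Z$.
\end{lemma}
\begin{proof}
The group $\tilde\Sigma=\Z^{(I)}\rtimes\Sigma$ acts affinely on $\Z^I$, and $\Sigma$ is the stabilizer of $0$. Let $\Sigma_1$ be the stabilizer of $1_Z$. Write $L(\tilde\Sigma)=L^\infty((-\pi,\pi]^I)\rtimes\Sigma$, with coordinate functions $h_j$. Define automorphisms $\alpha_t$ that fix every $h_j$ and satisfy
\[
\alpha_t(u_\gamma)=\exp\Big(it\sum_{j\in I}(1_Z-1_{\gamma Z})(j)\,h_j\Big)u_\gamma .
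\]
Let $\beta$ be the automorphism that fixes $L(\Sigma)$ and sends each $h_j$ to $-h_j$. Then $(\alpha_t)$ is a continuous one-parameter group, $\beta\alpha_t=\alpha_{-t}\beta$, and $\alpha_1(L(\Sigma))=L(\Sigma_1)$.

Suppose $\psi$ is a counterexample to the lemma, and let $x_n=\psi(g_n)$ be given by Theorem \ref{thm:popa}. For $\xi\in\tilde\Sigma\setminus\Sigma$, the group $\Sigma\cap\xi\Sigma\xi^{-1}$ fixes a non-zero finitely supported function, so it virtually fixes a point of $I$. For any $\xi\in\tilde\Sigma$, the group $\Sigma\cap\xi\Sigma_1\xi^{-1}$ preserves the set where $\xi\cdot1_Z\ge1$, and this set is commensurate with $Z$. The sets $\Sigma\cap\xi\Sigma\eta$ and $\Sigma\cap\xi\Sigma_1\eta$ are empty or cosets of these groups. Hence, for all $\eta\in\tilde\Sigma$,
\[
\norm{P_{\xi\Sigma\eta}x_n}_2\to0\quad(\xi\notin\Sigma),\qquad\qquad\norm{P_{\xi\Sigma_1\eta}x_n}_2\to0\quad(\xi\in\tilde\Sigma).
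\]
The second limit says that $\psi\not\prec\Sigma_1$ over $\tilde\Sigma$. The first gives $\langle x_nz,zx_n\rangle\to0$ for every $z\in M_r(L(\tilde\Sigma))$ with $P_\Sigma z=0$. So the commutant of $\psi(K)$ in $pM_r(L(\tilde\Sigma))p$ lies in $M_r(L(\Sigma))$, and it is fixed by $\beta$.

By property (T), for $t=2^{-k}$ small enough, the representation $\zeta\mapsto\psi(g)\zeta\alpha_t(\psi(g))^*$ has a non-zero invariant vector. Its polar part is a partial isometry $v\ne0$ with $\psi(g)v=v\alpha_t(\psi(g))$. Since $\beta(vv^*)=vv^*$, the element $\alpha_t(\beta(v)^*v)$ is a non-zero partial isometry, and it satisfies the same relation with $2t$ in place of $t$. After $k$ doublings we get $\psi\prec\Sigma_1$, a contradiction.
\end{proof}

\subsection{Commuting Kazhdan Representations}

In this subsection, $G$ is a group with an amenable normal subgroup whose quotient $Q$ is weakly amenable and bi-exact. We use the following dichotomy of Popa and Vaes.

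\begin{theorem}[{\cite[Theorem 1.4]{PV14}}]\label{thm:PV}
Let $B$ be a tracial von Neumann algebra, and let $D\subseteq q(B\ovt L(Q))q$ be a von Neumann subalgebra that is amenable relative to $B$. Then either $D\prec B$, or the normalizer of $D$ generates an algebra that is amenable relative to $B$.
\end{theorem}

\begin{lemma}\label{lem:dich}
Let $\pi:H\to G$ be a surjective homomorphism. Let $\psi_1,\psi_2$ be Kazhdan representations over $H$ with the same unit and commuting ranges. Then $\psi_1\prec\ker\pi$ or $\psi_2\prec\ker\pi$.
\end{lemma}
\begin{proof}
Let $\bar\pi:H\to Q$ be the induced map. By Lemma \ref{lem:cnd}, $\ker\bar\pi$ reduces to $\ker\pi$. So by Lemma \ref{lem:decomp}(1), it is enough to show that $\psi_i\prec\ker\bar\pi$ for some $i$. Embed $H$ into $H\times Q$ by $h\mapsto(h,\bar\pi(h))$, and put $B=M_r(L(H))$. Let $N_i\subseteq B\ovt L(Q)$ be the algebra generated by the range of $\psi_i$. By Theorem \ref{thm:popa}, $\psi_i\prec\ker\bar\pi$ if and only if $N_i\prec B$.

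Suppose $N_1\not\prec B$. Then $N_1$ has an abelian subalgebra $D\not\prec B$ by \cite[Corollary F.14]{BO08}. Since $N_2$ commutes with $D$, Theorem \ref{thm:PV} shows that $N_2$ is amenable relative to $B$. So $pL^2(\langle B\ovt L(Q),e_B\rangle)p$ has almost $N_2$-central unit vectors \cite[Theorem 2.1]{OP10}. By property (T) it has a non-zero $N_2$-central vector, and hence $N_2\prec B$ by \cite[Theorem 2.1]{Pop06}.
\end{proof}

As in the unique prime factorization theorem of \cite{OP04}, it follows that commuting representations must use different coordinates of a direct product. For $H=G_1\times\dots\times G_N$ and $J\subseteq\{1,\dots,N\}$, write $H_J=\prod_{j\in J}G_j$.

\begin{lemma}\label{lem:separate}
Let $H=G_1\times\dots\times G_N$ with each $G_j\cong G$, and let $\psi$ be a Kazhdan representation of $K_1\times\dots\times K_m$ over $H$. Then the unit $p$ is a finite sum of projections $z\in M_r(L(H))$ that commute with the range of $\psi$ and have the following property. There is a partition $\{1,\dots,N\}=J_1\sqcup\dots\sqcup J_m$, with empty parts allowed, such that for every $i$ and $\eps>0$, some finite set $F\subseteq H$ satisfies
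\[
\norm{x-P_{FH_{J_i}}x}_2\le\eps\qquad\text{for all }x\in\psi(K_i)z .
\]
\end{lemma}
\begin{proof}
Let $\pi_j:H\to G_j$ be the projection. Call a norm-bounded set of matrices over $L(H)$ \emph{$j$-bounded} if for each $\eps>0$ there is a finite $F\subseteq G_j$ such that $\norm{x-P_{\pi_j^{-1}(F)}x}_2\le\eps$ for all $x$ in the set. This property is preserved under left and right multiplication by fixed matrices.

Let $C_i$ be the commutant of $\psi(K_i)$ in $pM_r(L(H))p$. The elements $a\in C_i$ for which $\psi(K_i)a$ is $j$-bounded form a two-sided ideal with $\norm\cdot_2$-closed unit ball. This ideal therefore equals $C_iz_{ij}$ for a central projection $z_{ij}$ of $C_i$. Since $\psi(K_{i'})\subseteq C_i$ for $i'\ne i$, each $z_{ij}$ commutes with the whole range of $\psi$. It follows that the $z_{ij}$ commute with one another.

Suppose $e=(p-z_{ij})(p-z_{i'j})\neq0$ for some $i\ne i'$. Apply Lemma \ref{lem:dich} to the restrictions of $\psi(\cdot)e$ to $K_i$ and $K_{i'}$. Up to exchanging $i$ and $i'$, we get a partial isometry $v=ev\ne0$ and a representation $\psi'$ over $\ker\pi_j$ with $\psi(K_i)vv^*=v\psi'(K_i)v^*$. This set is $j$-bounded, so $vv^*\le z_{ij}$, contradicting $vv^*\le e$.

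Now let $z$ be an atom of the Boolean algebra generated by the $z_{ij}$. For each $j$, at most one $i$ satisfies $z\not\le z_{ij}$. Put $j$ in the corresponding $J_i$, or in $J_1$ if there is no such $i$. Then $\psi(K_i)z$ is $j$-bounded for every $j\notin J_i$, which is the claim.
\end{proof}

\subsection{Heights}

Let $M=L(\Lambda)$, and let $\Delta:M\to M\ovt M$ be the comultiplication $\Delta(\lambda_s)=\lambda_s\ot\lambda_s$. Comparing Fourier coefficients shows that a unitary $x$ lies in $\T\Lambda$ if and only if $\Delta(x)\in\T(x\ot x)$. Following \cite{Ioa11,IPV13}, the \emph{height} of $x\in M$ is $h_\Lambda(x)=\max_s|\hat x(s)|$.

\begin{theorem}[{\cite[Theorem 3.3]{IPV13}}]\label{thm:IPV}
Let $Y\in M\ovt M$ be a unitary. Suppose the flip of $Y$ is a scalar multiple of $Y$, and $(\Delta\ot\id)(Y)(Y\ot1)$ is a scalar multiple of $(\id\ot\Delta)(Y)(1\ot Y)$. Then $Y=\Delta(W^*)(W\ot W)$ for some unitary $W\in M$.
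\end{theorem}

Recall that a unitary representation is \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Its tensor product with any other representation is then also weakly mixing. We say that a homomorphism $g\mapsto u_g\in\cU(M)$ \emph{acts weakly mixingly} if its conjugation action on $L^2(M)\ominus\mathbb C1$ is weakly mixing. This property passes to tensor products of such homomorphisms.

The first part of the next theorem is a variant of \cite[Theorem 3.1]{IPV13} and \cite[Theorem 4.1]{KV17}, and Step 3 below follows their proofs. The latter result has an additional hypothesis on centralizers in $\Lambda$, which Steps 1 and 2 allow us to omit.

\begin{theorem}\label{thm:height}
Let $g\mapsto u_g$ be a homomorphism $K\to\cU(M)$ that acts weakly mixingly.
\begin{enumerate}
\item If $\inf_gh_\Lambda(u_g)>0$, there is a unitary $W\in M$ with $Wu_gW^*\in\T\Lambda$ for all $g$.
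\item If $x\in\cU(M)$, and both $u_g$ and $xu_gx^*$ lie in $\T\Lambda$ for all $g$, then $x\in\T\Lambda$.
\end{enumerate}
\end{theorem}
\begin{proof}
In (2), the unitary $(x\ot x)^*\Delta(x)$ is an eigenvector for conjugation by every $u_g\ot u_g$. It is therefore a scalar, and so $x\in\T\Lambda$.

For (1), let $\Delta_k(\lambda_s)=\lambda_s^{\ot k}$, and define $\rho_k(g)\xi=\Delta_k(u_g)\,\xi\,(u_g^{\ot k})^*$ on $L^2(M^{\ot k})$.

\emph{Step 1. If $\rho_k$ is not weakly mixing, then $\Delta_k(u_g)=\chi(g)Yu_g^{\ot k}Y^*$ for some unitary $Y$ and character $\chi$.} Arrange an orthonormal basis of an irreducible subrepresentation $\pi$ of dimension $n<\infty$ into a row $Y$. Then $\Delta_k(u_g)Y=Y(\pi(g)\ot u_g^{\ot k})$. The spectral projections of $Y^*Y$ commute with every $\pi(g)\ot u_g^{\ot k}$. By weak mixing they lie in $M_n(\mathbb C)\ot1$, and by irreducibility they are scalars. Thus $Y^*Y=1_n$, and $n=\tau(YY^*)\le1$. So $n=1$ and $Y$ is unitary.

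\emph{Step 2. Some $\rho_k$ with $k\ge2$ is not weakly mixing.} Otherwise $\bigoplus_{k\ge2}\rho_k$ is weakly mixing, so there are $g_n\in K$ with $\langle\rho_k(g_n)1,1\rangle\to0$ for all $k\ge2$. List the Fourier coefficients of $u_{g_n}$ as $a_{n,1},a_{n,2},\dots$ in order of decreasing modulus. Then
\[
\langle\rho_k(g_n)1,1\rangle=\sum_i|a_{n,i}|^2\,\overline{a_{n,i}}^{\,k-1}\qquad\text{and}\qquad|a_{n,i}|\le i^{-1/2}.
\]
Pass to a subsequence along which $a_{n,i}\to b_i$ for every $i$. We have $b_1\ne0$ by hypothesis, and $\sum_i|b_i|^2\,\overline{b_i}^{\,k-1}=0$ for all $k\ge2$. Divide by $|b_1|^{k-1}$, and let $k\to\infty$ along a sequence for which $(\overline{b_i}/|b_1|)^{k-1}\to1$ for the finitely many $i$ with $|b_i|=|b_1|$. The limit is at least $|b_1|^2$, a contradiction.

\emph{Step 3. The representation $\rho_2$ is not weakly mixing.} By Steps 1 and 2, $g\mapsto\Delta_k(u_g)$ acts weakly mixingly for some $k\ge2$. So does $g\mapsto\Delta(u_g)$, because $\Delta_k=(\id\ot\Delta_{k-1})\Delta$. We have
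\[
\tau\big((u_g\ot\Delta(u_g))(\Delta(u_g)\ot u_g)^*\big)=\sum_s|\hat u_g(s)|^4\ge h_\Lambda(u_g)^4 .
\]
Hence the element $U$ of least $2$-norm in the closed convex hull of these products is non-zero, and it satisfies $(u_g\ot\Delta(u_g))U=U(\Delta(u_g)\ot u_g)$. By weak mixing $U^*U$ is a scalar, so we may take $U$ unitary. Then $Z=(1\ot U)(U\ot1)$ satisfies
\[
(u_g\ot u_g\ot\Delta(u_g))Z=Z(\Delta(u_g)\ot u_g\ot u_g).
\]
Thus the tensor product of a representation on the first two legs with $\rho_2$ on the last two legs has a non-zero invariant vector. This proves Step 3.

By Step 1, $\Delta(u_g)=\chi(g)Y(u_g\ot u_g)Y^*$. The map $\Delta$ is symmetric and coassociative, while $\{u_g^{\ot2}\}$ and $\{u_g^{\ot3}\}$ have trivial relative commutants. So $Y$ satisfies the hypotheses of Theorem \ref{thm:IPV}. For the resulting $W$, we get $\Delta(Wu_gW^*)=\chi(g)(Wu_gW^*)^{\ot2}$, as required.
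\end{proof}

\section{R\"over--Nekrashevych and Houghton-like Groups}\label{sec:groups}

\subsection{Admissible Self-similar Groups}

Let $A$ be an alphabet with $d\ge2$ letters, and let $\Can=A^\N$. The \emph{cone} of a finite word $w$ is $w\Can$. A group $G$ of automorphisms of the rooted tree of words is \emph{self-similar} if for all $g\in G$ and all $w$, there is a \emph{section} $g|_w\in G$ with $g(w\xi)=g(w)\,g|_w(\xi)$ for $\xi\in\Can$.

Call a homeomorphism $\gamma$ of $\Can$ \emph{regular at $w$} if there are a word $w'$ and $g\in G$ with $\gamma(w\xi)=w'g(\xi)$ for all $\xi$. By self-similarity, it is then regular at every extension of $w$. The \emph{R\"over--Nekrashevych group} $V=V_d(G)$ consists of the homeomorphisms that are regular at all sufficiently long words. For $g\in G$, let $g_{[w]}\in V$ send $w\xi$ to $wg(\xi)$ and fix everything outside $w\Can$.

The \emph{virtual centralizer} of a subgroup $K\le\Gamma$ is the group of elements of $\Gamma$ that commute with a finite-index subgroup of $K$. We call $K$ \emph{relatively ICC} if this group is trivial. Equivalently, $K$ acts weakly mixingly on $L(\Gamma)$.

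\begin{definition}\label{def:admissible}
An infinite self-similar group $G$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] $G$ has property (T), and it has an amenable normal subgroup with weakly amenable, bi-exact quotient.
\item[(b)] No non-trivial element of $G$ fixes a cone pointwise.
\item[(c)] For every word $w$, the homomorphism $g\mapsto g|_w$ from the stabilizer of $w$ to $G$ has finite-index image.
\item[(d)] $G$ is relatively ICC in $V_d(G)$.
\end{enumerate}
\end{definition}

Examples come from affine actions of the kind used by Scott \cite{Sco84}. Identify $\Z_2^n$ with $A^\N$, where $A=\{0,1\}^n$, by binary expansion.

\begin{proposition}\label{prop:affine}
Let $Q\le\mathrm{GL}_n(\Z)$ be an infinite, weakly amenable, bi-exact group with property (T), all of whose finite-index subgroups are irreducible on $\mathbb R^n$. Then $G=\Z^n\rtimes Q$, acting affinely on $\Z_2^n$, is an admissible self-similar group.
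\end{proposition}
\begin{proof}
A word $w$ of length $k$ has a value $\bar w\in\Z^n$, and $w\xi=\bar w+2^k\xi$. The section of $g(x)=Bx+c$ at $w$ is
\[
\xi\mapsto B\xi+2^{-k}\big(B\bar w+c-\overline{g(w)}\big),
\]
which belongs to $G$. Every map $\xi\mapsto B\xi+c'$ in $G$ is the section of an element fixing $w$: take $c=\bar w-B\bar w+2^kc'$. This gives self-similarity and (c). Condition (b) holds because an affine map is determined on any non-empty open set.

By Furstenberg's lemma, $Q$ preserves no probability measure on the projective space of the dual of $\mathbb R^n$. So the pair $(G,\Z^n)$ has relative property (T) by Burger's criterion \cite{Bur91}, and (a) follows.

For (d), let $\gamma\in V_d(G)$ commute with a finite-index subgroup $G_1$ of $G$. On a small cone, $\gamma$ agrees with an affine map $\alpha$ with rational coefficients. Then $\alpha$ commutes with the stabilizer of that cone in $G_1$, which has finite index in $G$. Commuting with a finite-index group of translations makes $\alpha$ a translation. Its translation vector is fixed by a finite-index subgroup of $Q$, so it is zero. Hence $\gamma=1$.
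\end{proof}

\begin{example}\label{ex:Sp}
Let $\mathcal O=\Z[i,j,k]$ be the ring of integral quaternions, and let $Q\le\mathrm{GL}_3(\mathcal O)$ be the group preserving $|x_1|^2+|x_2|^2-|x_3|^2$. It is an arithmetic lattice in $\mathrm{Sp}(2,1)$. So it has property (T) \cite{BHV08}, and it is weakly amenable and bi-exact \cite[Section 2]{PV14}. By Borel density, its finite-index subgroups are irreducible on $\mathbb H^3=\mathbb R^{12}$. Therefore $\Z^{12}\rtimes Q$ is admissible, with $d=2^{12}$. It is of type $F_\infty$ by \cite{BS73}.
\end{example}

From now on, $G$ is admissible and $V=V_d(G)$. By property (T), the commutator subgroup $G'$ has finite index in $G$. The commutator subgroup $V'$ is simple \cite[Theorem 4.7]{Nek18} and has finite index in $V$ \cite[Section 3]{SWZ19}. Hence every finite-index subgroup of $V$ contains $V'$. We put
\[
B_k=\prod_{|w|=k}G_{[w]}\le V\qquad\text{and}\qquad K_k=\prod_{|w|=k}(G')_{[w]}\le V'.
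\]
The group $G\cap K_k$ has finite index in $G$, and each of its elements factors as $g=\prod_{|w|=k}(g|_w)_{[w]}$.

\begin{lemma}\label{lem:conj}
If $|w|,|w'|\ge2$, there is $\nu\in V'$ with $\nu g_{[w]}\nu^{-1}=g_{[w']}$ for all $g\in G$.
\end{lemma}
\begin{proof}
Choose words $z,z'$ whose cones are disjoint from each other and from $w\Can\cup w'\Can$. The $3$-cycles of cones $(w\ z\ z')$ and $(w'\ z\ z')$, defined by replacing prefixes, are commutators. Take $\nu=(w'\ z\ z')^{-1}(w\ z\ z')$.
\end{proof}

The union of the boundaries of the fixed sets of elements of $V$ is meager and $V$-invariant. Fix a $V$-orbit $X$ outside this union. It is countable and dense, so $V\le\sym(X)$, and every non-trivial element of $V$ moves infinitely many points of $X$. By (b), if $g\neq1$, then the set of points of $X$ moved by $g_{[w]}$ is exactly $X\cap w\Can$.

\subsection{A Shift-similar Closure}

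We use the notation of \cite[Section 3]{BD26}. The group $\sym^*(\N)$ consists of the germs $[f]$ of bijections between cofinite subsets of $\N$. It contains the germ $t$ of $j\mapsto j+1$, and it has an index homomorphism to $\Z$ sending $t$ to $1$. Let $X_n=\{1,\dots,n\}\times\N$, and let $\sym_{ends}(X_n)$ be the group of permutations preserving each ray up to a finite set. Taking the germs along the rays defines a homomorphism
\[
(\phi_1,\dots,\phi_n):\sym_{ends}(X_n)\to\sym^*(\N)^n .
\]
Its kernel is the finitary group $S_\infty(X_n)$, and its image consists of the tuples whose indices sum to zero.

A group $\Gamma\le\sym(\N)$ is \emph{shift-similar} if it is closed under deleting an arrow $j\mapsto g(j)$ and closing up the two gaps. This operation turns the germ $[g]$ into $t^{-1}[g]t$. An infinite shift-similar group contains $S_\infty(\N)$ \cite[Theorem 3.12]{MZ}. The \emph{Houghton-like group} $H_n(\Gamma)$ consists of the $h\in\sym_{ends}(X_n)$ for which every $\phi_k(h)$ has the form $t^{r_k}[g_k]t^{-s_k}$ with $g_k\in\Gamma$ and $r_k,s_k\ge0$. It contains $S_\infty(X_n)$ and $\Gamma^n$.

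\begin{lemma}\label{lem:enum}
There is an identification of $X$ with $\N$ for which the subgroup $\Xi=\langle[V],t\rangle$ of $\sym^*(\N)$ is the free product $V*\Z$.
\end{lemma}
\begin{proof}
For any identification, $V$ and $\langle t\rangle\cong\Z$ embed into $\sym^*(\N)$. So it suffices to arrange that every word $\nu_mt^{n_m}\cdots\nu_1t^{n_1}$, with $m\ge1$, $1\ne\nu_i\in V$ and $n_i\ne0$, moves infinitely many points. List these words so that each occurs infinitely often, and enumerate $X$ in finite stages.

To treat one word, choose $y_0,x_1,\dots,x_m\in X$ such that these points and the points $y_i=\nu_i(x_i)$ are all distinct and not yet enumerated. For each $i$, append a string of $|n_i|+1$ points to the enumeration. It runs from $y_{i-1}$ to $x_i$ if $n_i>0$, and from $x_i$ to $y_{i-1}$ if $n_i<0$, with new points in between. Finally append $y_m$, and then the first unused point in some fixed listing of $X$. The word now sends $y_0$ to $y_m\ne y_0$.
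\end{proof}

Fix this identification, and let $\overline V$ be the smallest shift-similar group containing $V$. The permutations with germ in $\Xi$ form a shift-similar group, so $[\overline V]\le\Xi$. Define
\[
\Omega_n=\{g\in\sym_{ends}(X_{n+1}):\phi_1(g),\dots,\phi_n(g)\in\Xi\text{ and }\phi_{n+1}(g)\in\langle t\rangle\}.
\]
The extra ray serves to balance the indices: $(\phi_1,\dots,\phi_n)$ maps $\Omega_n$ onto $\Xi^n$, with kernel $S_\infty(X_{n+1})$. We regard $V^n$ and $H_n(\overline V)$ as subgroups of $\Omega_n$ acting trivially on the last ray.

\subsection{Boxes}

We now locate the Kazhdan representations over $\Omega_n$.

\begin{definition}
Let $\Sigma\le\sym(Y)$. A \emph{box of rank $N\ge0$} is a subgroup $G_1\times\dots\times G_N$ of $\Sigma$, with each $G_j\cong G$, for which there are pairwise disjoint sets $Y_1,\dots,Y_N\subseteq Y$ such that every non-trivial element of $G_j$ has support exactly $Y_j$.
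\end{definition}

For example, $B_k^n$ is a box in $\Omega_n$. Conjugates and subproducts of boxes are boxes.

\begin{proposition}\label{prop:boxes}
The group $\Omega_n$ reduces to the family of its boxes.
\end{proposition}
\begin{proof}
Put $Y=X_{n+1}$ and $S=S_\infty(Y)$. We make three reductions and combine them by Lemma \ref{lem:decomp}(2).

\emph{Step 1. $\Omega_n$ reduces to $S\rtimes V^n$.} Let $\Omega^{(k)}$ be the subgroup on which $\phi_1,\dots,\phi_k$ take values in $[V]$. Thus $\Omega^{(0)}=\Omega_n$ and $\Omega^{(n)}=S\rtimes V^n$. For $k<n$, the map $\phi_{k+1}$ sends $\Omega^{(k)}$ onto $\Xi=V*\Z$, so $\Omega^{(k)}$ acts on the Bass--Serre tree. Apply Lemma \ref{lem:comm}, where $I$ is the set of oriented edges and $Z$ is the set of those pointing away from a base vertex $o$. Since $|\gamma Z\triangle Z|=2\operatorname{dist}(o,\gamma o)$, each of the resulting subgroups has bounded orbits, and so fixes a vertex. Hence $\Omega^{(k)}$ reduces to the pair consisting of $\Omega^{(k+1)}$ and the preimage of $\langle t\rangle$. By Lemma \ref{lem:cnd}, the latter reduces to the kernel of $\phi_{k+1}$ in $\Omega^{(k)}$, which lies in $\Omega^{(k+1)}$.

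\emph{Step 2. $S\rtimes V^n$ reduces to the groups $S\rtimes B_R^n$, $R\in\N$.} We use the zipper action of Farley and Hughes \cite{Hug09}. Let $V$ act by left composition on the set of continuous maps $\Can\to\Can$ modulo right composition with $G$. Let $Z$ be the set of classes of the maps $\xi\mapsto w\xi$. Then $|\gamma Z\setminus Z|$ is the number of words at which $\gamma$ is not regular. So $\ell(\gamma)=|\gamma Z\triangle Z|$ is finite and conditionally negative definite.

Suppose $\ell(\gamma)\le R$. Then $\gamma$ is regular at every word of length $R$, since otherwise it would fail to be regular at $R+1$ prefixes. Therefore $\gamma\in\nu B_R$, where $\nu$ is a prefix replacement taking the cones of level $R$ to a partition of $\Can$ into $d^R$ cones. There are only finitely many such $\nu$. Now apply Lemma \ref{lem:cnd} to the sum of $\ell$ over the $n$ coordinates.

\emph{Step 3. If $H=G_1\times\dots\times G_N$ is a box, then $S\rtimes H$ reduces to the subproducts of $H$.} We induct on $N$. For $N=0$, apply Lemma \ref{lem:cnd} to the amenable group $S$. For $N\geq1$, let $Y'=\bigcup_jY_j$, and write $\bar\gamma\in H$ for the image of $\gamma\in S\rtimes H$. Apply Lemma \ref{lem:comm} to the action $\gamma(y,y')=(\gamma y,\bar\gamma y')$ on $I=Y\times Y'$, with $Z=\{(y',y'):y'\in Y'\}$.

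Let $\Sigma'$ be one of the resulting subgroups. Suppose first that its image in $H$ has a finite orbit in some $Y_j$. Since $G_j$ acts freely on $Y_j$, a finite-index subgroup of $\Sigma'$ lies in $S\rtimes\prod_{i\ne j}G_i$, and the induction hypothesis applies. This covers the point stabilizers.

Otherwise $\Sigma'$ is the stabilizer of a set $Z'$ commensurate with $Z$, and its image has no finite orbit in $Y'$. Call $y$ a partner of $y'$ if $(y,y')\in Z'$. The points $y'$ that do not have exactly one partner, or that share a partner with another point, form a finite invariant set. This set is therefore empty. So $Z'$ is the graph of an injection $Y'\to Y$ that is the identity outside a finite set. The injection extends to some $s\in S$, and then $Z'=sZ$. Thus $s^{-1}\Sigma's$ is the stabilizer of $Z$, namely $S_\infty(Y\setminus Y')\times H$. This group reduces to $H$ by Lemma \ref{lem:cnd}.
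\end{proof}

\section{Concentration of Fourier Coefficients}\label{sec:count}

Fix a free ultrafilter $\omega$ on $\N$, and write $\Sigma^\omega$ for the algebraic ultrapower of a group $\Sigma$. The unitaries $(u_{\gamma_n})_\omega$ generate a von Neumann subalgebra
\[
\cT=L(\Sigma^\omega)\subseteq L(\Sigma)^\omega,
\]
which contains $L(\Sigma)$. Let $E$ be the conditional expectation onto $\cT$. We call $x=(x_n)_\omega$ \emph{flat} if $E(x)=0$. This is equivalent to $\lim_\omega h_\Sigma(x_n)=0$. A homomorphism $\theta:V'\to\cU(L(\Sigma))$ induces a homomorphism $(V')^\omega\to\cU(L(\Sigma)^\omega)$, which we also denote by $\theta$.

\begin{theorem}\label{thm:tight}
Let $\Sigma$ be a countable permutation group that reduces to its boxes, and let $\theta:V'\to\cU(L(\Sigma))$ be any homomorphism. Then $\theta(K_k^\omega)\subseteq\cT$ for every $k\ge2$.
\end{theorem}

We start with the lemma that counts degrees of freedom.

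\begin{lemma}\label{lemma:freedom}
Let $H=H_1\times\dots\times H_m$ be a box in $\Sigma$, written as a product of subproducts, and let $D$ be a box of rank at most $n_0$. Let $a_i\in L(H_i)^\omega$, and suppose that more than $n_0$ of the $a_i$ are flat. Then $u_ca_1\cdots a_m$ is orthogonal to $u_\gamma L(D)^\omega u_{\gamma'}$ for all $c,\gamma,\gamma'\in\Sigma$.
\end{lemma}
\begin{proof}
Let $S=\{h\in H:ch\in\gamma D\gamma'\}$. If $h,h'\in S$, then $h^{-1}h'$ lies in the box $\tilde D=\gamma'^{-1}D\gamma'$. The support of a non-trivial element of $\tilde D$ contains one of the at most $n_0$ sets attached to $\tilde D$. The groups $H_i$ have disjoint supports, so $\tilde D\cap H_i\ne\{1\}$ for at most $n_0$ indices $i$.

Choose $i$ such that $a_i$ is flat and $\tilde D\cap H_i=\{1\}$. Then the $i$-th coordinate of an element of $S$ is determined by its other coordinates. Writing $a_j=(a_{j,n})_\omega$ with $a_{j,n}\in L(H_j)$ bounded, we obtain
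\[
\norm{P_{\gamma D\gamma'}(u_ca_{1,n}\cdots a_{m,n})}_2^2=\sum_{h\in S}\prod_j|\hat a_{j,n}(h_j)|^2\le h_\Sigma(a_{i,n})^2\prod_{j\ne i}\norm{a_{j,n}}_2^2 .
\]
The right-hand side tends to $0$ along $\omega$.
\end{proof}

The essential feature of the next proposition is that $n_0$ does not depend on the level $k$.

\begin{proposition}\label{prop:count}
Let $\Sigma$ and $\theta$ be as in Theorem \ref{thm:tight}. For every $\eps>0$ there is $n_0\in\N$ with the following property. For all $k$ and all $g\in(G\cap K_k)^\omega$, the unitaries $x_w=\theta((g|_w)_{[w]})$ satisfy
\[
\sum_{|w|=k}\norm{x_w-E(x_w)}_2^2\le n_0+\eps^2d^k .
\]
\end{proposition}
\begin{proof}
\emph{Step 1. The choice of $n_0$.} The group $G\cap V'$ has property (T). Apply Lemma \ref{lem:decomp}(1) to the restriction of $\theta$ to this group. Choose finitely many indices $b$ such that $q=\sum_bv_bv_b^*$ satisfies $\norm{1-q}_2\le\eps$, and let $n_0$ bound the ranks of the corresponding boxes. Let $\mathcal L\subseteq L^2(L(\Sigma)^\omega)$ be the closed span of the spaces $u_\gamma L(D)^\omega u_{\gamma'}$, where $\gamma,\gamma'\in\Sigma$ and $D$ is a box of rank at most $n_0$. It is an $L(\Sigma)$-bimodule.

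Now fix $k$ and $g$, and put $x=\theta(g)=\prod_{|w|=k}x_w$. Then
\begin{equation}\label{eq:L}
xq=\sum_bv_b\psi_b(g)v_b^*\in\mathcal L .
\end{equation}

\emph{Step 2. Separating the sections.} Apply Lemma \ref{lem:decomp}(1) to the restriction of $\theta$ to $K_k=\prod_w(G')_{[w]}$. Then cut each resulting piece by the projections from Lemma \ref{lem:separate}. We obtain a countable family of row matrices $v$ over $L(\Sigma)$ with $\sum_vvv^*=1$. To each $v$ are attached a box $H=\prod_{|w|=k}H_w$, written as a product of subproducts, and a Kazhdan representation $\psi$ of $K_k$ over $H$ with unit $p$, such that:
\begin{enumerate}
\item $v=vp$ and $\theta(h)v=v\psi(h)$ for all $h\in K_k$;
\item the elements of $\psi((G')_{[w]})$ are uniformly approximable in $2$-norm by their projections onto finite unions of cosets of $H_w$.
\end{enumerate}

Fix one such $v$. The algebras $L(H_w)^\omega$ commute and are independent for the trace, so they generate a copy of
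\[
\mathcal A=\overline{\bigotimes}_{|w|=k}L(H_w)^\omega\subseteq L(H)^\omega .
\]
Let $E_w:\mathcal A\to\mathcal A$ be the conditional expectation that applies $E$ to the $w$-th tensor factor and the identity to the others. The maps $E_w$ commute, and they are $L(H)$-bimodular.

Put $y_w=\psi((g|_w)_{[w]})$ and $y=\prod_wy_w$. The $y_w$ commute, and $x_wv=vy_w$ and $xv=vy$. By (2), the entries of $y_w$ lie in $L(H_w)^\omega\ovt\overline\bigotimes_{w'\ne w}L(H_{w'})$. Hence $E_w(y_w)=E(y_w)$, and $E_w(y_{w'})=y_{w'}$ for $w'\ne w$. It follows that
\begin{equation}\label{eq:y}
y-E_w(y)=(y_w-E(y_w))\prod_{w'\ne w}y_{w'} .
\end{equation}

\emph{Step 3. Counting the flat coordinates.} Consider the closed subspace
\[
\mathcal B=\bigoplus_{c\in\Sigma/H}u_cL^2(\mathcal A)\subseteq L^2(L(\Sigma)^\omega).
\]
It contains $L(\Sigma)\mathcal A$. The formula $E_w(u_ca)=u_cE_w(a)$ extends the $E_w$ to commuting orthogonal projections on $\mathcal B$ that commute with the left action of $L(\Sigma)$. We apply them entrywise to the row $\eta=xv=vy$, whose entries lie in $\mathcal B$. In \eqref{eq:y}, the product over $w'\neq w$ is a unitary with support $p$. Since $E$ is $L(\Sigma)$-bimodular, we get
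\begin{equation}\label{eq:eta}
\norm{(1-E_w)\eta}_2=\norm{v(y_w-E(y_w))}_2=\norm{(x_w-E(x_w))v}_2 .
\end{equation}

Let $\Pi$ be the spectral projection of $\sum_w(1-E_w)$ for the interval $(n_0,\infty)$. Its range is the closed span of the vectors $u_c\prod_wa_w$, where $a_w\in L(H_w)^\omega$ and more than $n_0$ of the $a_w$ are flat. By Lemma \ref{lemma:freedom}, this range is orthogonal to $\mathcal L$. The entries of $xqv$ lie in $\mathcal L$ by \eqref{eq:L}, so $\norm{\Pi\eta}_2\le\norm{x(1-q)v}_2$. Since $\sum_w(1-E_w)\le n_0+d^k\Pi$, equation \eqref{eq:eta} yields
\[
\sum_{|w|=k}\norm{(x_w-E(x_w))v}_2^2\le n_0\norm v_2^2+d^k\norm{(1-q)v}_2^2 .
\]
Finally, sum over $v$. Because $\sum_vvv^*=1$, we have $\sum_v\norm{av}_2^2=\norm a_2^2$ for all $a\in L(\Sigma)^\omega$, and the proposition follows.
\end{proof}

It remains to average over $g$.

\begin{proof}[Proof of Theorem \ref{thm:tight}]
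For $h\in(G')^\omega$ and $|w|\ge2$, put $\varphi(h)=\norm{E(\theta(h_{[w]}))}_2^2$. By Lemma \ref{lem:conj} and the inclusion $L(\Sigma)\subseteq\cT$, this does not depend on $w$. Fix one such word $w_0$, and let $\rho(h)$ be conjugation by $\theta(h_{[w_0]})$ on $L^2(\langle L(\Sigma)^\omega,e_\cT\rangle)$. The Jones projection $\xi=e_\cT$ is a unit vector, and $\varphi(h)=\langle\rho(h)\xi,\xi\rangle$. The constant sequences $G'\le(G')^\omega$ fix $\xi$. Let $\xi_0$ be the vector of least norm in the closed convex hull of the orbit of $\xi$, that is, the projection of $\xi$ onto the invariant vectors.

Let $k\ge2$ and $|w|=k$. By (c), the section homomorphism $s_w:G\cap K_k\to G'$ has finite-index image. So every element of $(G')^\omega$ has the form $s_w(g)c$, with $g\in(G\cap K_k)^\omega$ and $c\in G'$ constant. Thus $\xi$ has the same orbit under $\rho\circ s_w$ as under $\rho$, and its projection onto the $\rho\circ s_w$-invariant vectors is again $\xi_0$. Consequently $\bigoplus_w\xi_0$ lies in the closed convex hull of the orbit of $\bigoplus_w\xi$ under $\bigoplus_w\rho\circ s_w$.

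Proposition \ref{prop:count} says that $\sum_w(1-\varphi(s_w(g)))\le n_0+\eps^2d^k$ for every $g\in(G\cap K_k)^\omega$. Passing to the closed convex hull gives
\[
d^k(1-\norm{\xi_0}^2)\le n_0+\eps^2d^k .
\]
Letting $k\to\infty$ and then $\eps\to0$, we find $\xi_0=\xi$, and so $\varphi\equiv1$. This means that $\theta(h_{[w]})\in\cT$ for all $h\in(G')^\omega$ and $|w|\ge2$. Since $\cT$ is an algebra, the theorem follows.
\end{proof}

\section{W*-superrigid Groups and Prime Factors}\label{sec:main}

\subsection{W*-superrigid Groups}

The following theorem contains Theorems \ref{A} and \ref{C}.

\begin{theorem}\label{thm:main}
Let $G$ be admissible and $V=V_d(G)$. Let $\Gamma$ be a finite direct product of groups, each of which is a finite-index subgroup of $V$, the group $\overline V$, or a Houghton-like group $H_m(\overline V)$. Then $\Gamma$ is ICC and W*-superrigid.
\end{theorem}
\begin{proof}
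Let the direct factors act on disjoint sets of rays. For some $n$ we then have $(V')^n\le\Gamma\le\Omega_n$, with $\Gamma$ acting trivially on the last ray. In the same way, $\Gamma\times\Gamma\le\Omega_{2n}$.

We first check that $G^n\cap\Gamma$ is relatively ICC in $\Gamma$. Suppose $\gamma\in\Gamma$ commutes with a finite-index subgroup of $G^n$. In a free product, the centralizer of a non-trivial element of a free factor lies in that factor. So $\phi_i(\gamma)\in[V]$ for $i\le n$, and $\phi_i(\gamma)=1$ by (d). Hence $\gamma$ is finitary. Its support is a finite subset of $X_n$ invariant under a finite-index subgroup of $G^n$, and is therefore empty. It follows that $\Gamma$ is ICC, and that any subgroup of $\Gamma$ containing a finite-index subgroup of $G^n$ is relatively ICC.

Now identify $M=L(\Gamma)$ with $L(\Lambda)$ by a given isomorphism, and let $\Delta$ be the comultiplication of $\Lambda$.

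\emph{Step 1. For each $k\ge2$, there is a unitary $W_k$ with $W_ku_gW_k^*\in\T\Lambda$ for all $g\in K_k^n$.} View $g\mapsto\Delta(u_g)$ as a homomorphism from $(V')^n$ to the unitary group of $L(\Gamma\times\Gamma)\subseteq L(\Omega_{2n})$. By Proposition \ref{prop:boxes}, Theorem \ref{thm:tight} applies to its restriction to each of the $n$ copies of $V'$. So for every sequence $g_j\in K_k^n$, the unitary $(\Delta(u_{g_j}))_\omega$ lies in $\cT$. In particular it is not flat, and hence
\[
\inf_{g\in K_k^n}h_{\Gamma\times\Gamma}(\Delta(u_g))>0 .
\]
For $a,b\in\Gamma$, the Cauchy--Schwarz inequality gives
\[
|\tau(\Delta(u_g)(u_a\ot u_b)^*)|=\Big|\sum_{s\in\Lambda}\tau(u_g\lambda_s^*)\,\tau(\lambda_su_a^*)\,\tau(\lambda_su_b^*)\Big|\le h_\Lambda(u_g).
\]
Thus $h_\Lambda(u_g)$ is bounded below on $K_k^n$. This group is relatively ICC in $\Gamma$, so Theorem \ref{thm:height}(1) provides $W_k$.

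After a unitary conjugation, we may assume that $W_2=1$. Consider the subgroup
\[
\Gamma_0=\{\gamma\in\Gamma:u_\gamma\in\T\Lambda\}.
\]
Theorem \ref{thm:height}(2) gives the following rule:
\begin{equation}\label{eq:rule}
\text{if }\Gamma_0\cap\gamma^{-1}\Gamma_0\gamma\text{ is relatively ICC in }\Gamma,\text{ then }\gamma\in\Gamma_0 .
\end{equation}

\emph{Step 2. $\Gamma_0$ contains $(V')^n$.} Theorem \ref{thm:height}(2), applied to $K_2^n\cap K_k^n$, shows that $W_k\in\T\Lambda$. So $K_k^n\le\Gamma_0$ for all $k\ge2$. Let $\gamma\in(V')^n$, and choose $k\ge2$ such that each coordinate of $\gamma$ is regular at all words of length $k$. Each coordinate then conjugates $K_k$ onto a product $\prod_{w'}(G')_{[w']}$, taken over a partition of $\Can$ into cones. For large $l$, a finite-index subgroup of this product lies in $K_l$. Hence $\Gamma_0\cap\gamma^{-1}\Gamma_0\gamma$ contains a finite-index subgroup of $K_k^n$, and $\gamma\in\Gamma_0$ by \eqref{eq:rule}.

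\emph{Step 3. $\Gamma_0$ contains every transposition $\sigma=(x\ y)$ that belongs to $\Gamma$.} Let $K$ be the pointwise stabilizer of $\{x,y\}$ in $(V')^n$. On each ray, $K$ contains $(G')_{[w]}$ for every cone $w\Can$ avoiding $x$ and $y$. Suppose $\gamma\in\Gamma$ commutes with a finite-index subgroup of $K$. As before, each $\phi_i(\gamma)$ comes from an element of $V$. By (b), this element preserves all the cones just described, so it is trivial. Thus $\gamma$ is finitary. Every point of $X_n\setminus\{x,y\}$ has an infinite $K$-orbit, so $\gamma\in\{1,\sigma\}$. The virtual centralizer of $K$ in $\Gamma$ is therefore $\{1,\sigma\}$.

Consequently, the finite-dimensional subspaces of $L^2(M)$ that are invariant under conjugation by $K$ span the space $\mathbb C1+\mathbb Cu_\sigma$. By Step 2, $K$ acts on $\ell^2(\Lambda)$ through conjugation by a subgroup of $\Lambda$. So the same span is $\ell^2(C)$, where $C$ is the virtual centralizer of that subgroup in $\Lambda$. Hence $C=\{e,s\}$ has order two. Since $\tau(u_\sigma)=0$, we get $u_\sigma\in\T\lambda_s$.

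\emph{Step 4. $\Gamma_0=\Gamma$.} In each direct factor of $\Gamma$, take the subgroup $V'$ if the factor has finite index in $V$, and the finitary symmetric group otherwise. The product of these subgroups is normal and relatively ICC in $\Gamma$. It lies in $\Gamma_0$ by Steps 2 and 3, so $\Gamma_0=\Gamma$ by \eqref{eq:rule}.

We can now write $u_\gamma=\chi(\gamma)\lambda_{\delta(\gamma)}$ for a character $\chi$ and a homomorphism $\delta:\Gamma\to\Lambda$. Both families of unitaries are orthonormal bases of $L^2(M)$, so $\delta$ is bijective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Let $G$ be the group in Example \ref{ex:Sp}. Since $G$ is of type $F_\infty$, so is $V=V_d(G)$ \cite[Section 4]{SWZ19}. The infinite simple group $V'$ has finite index in $V$. So it is of type $F_\infty$, and it is W*-superrigid by Theorem \ref{thm:main}.
\end{proof}

\subsection{Prime Factors}

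We now apply Theorem \ref{thm:main} to $\Gamma\times\Gamma$. The use of a partial flip to detect tensor decompositions is a familiar device; see for example \cite{IM22}.

\begin{theorem}[Theorem \ref{D}]\label{thm:prime}
Let $\Gamma$ be a finite-index subgroup of $V$, the group $\overline V$, or $H_n(\overline V)$ for some $n\ge1$. Then $M=L(\Gamma)$ is prime, has trivial fundamental group, and does not have property Gamma.
\end{theorem}
\begin{proof}
The group $\Gamma$ contains a relatively ICC subgroup with property (T). So it is not inner amenable \cite[Section 5]{BD26}, and $M$ does not have property Gamma \cite{Eff75}.

Next, $\Gamma$ has a simple normal subgroup $N$ with trivial centralizer, namely $V'$ or the finitary alternating group. The minimal normal subgroups of $\Gamma\times\Gamma$ are $N\times1$ and $1\times N$, and their centralizers are the two copies of $\Gamma$. Hence every automorphism of $\Gamma\times\Gamma$ preserves or exchanges these copies. By Theorem \ref{thm:main}, every automorphism of $M\ovt M$ is, up to an inner automorphism, either of the form $\alpha_1\ot\alpha_2$ or the composition of such a map with the flip.

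Suppose $M=M_1\ovt M_2$ with $M_1$ and $M_2$ diffuse. Let $\alpha$ be the automorphism of $M\ovt M$ that exchanges the two copies of $M_1$ and fixes both copies of $M_2$. Then $\alpha(M\ot1)$ contains $1\ot M_1$ and $M_2\ot1$, and it is unitarily conjugate to $M\ot1$ or to $1\ot M$. But if $x_j$ is a weakly null sequence of unitaries in $M_1$, then $\norm{E_{M\ot1}(a(1\ot x_j)b)}_2\to0$ for all $a,b\in M\ovt M$. This excludes the first case. The second is excluded in the same way using $M_2$. So $M$ is prime.

Finally, an element $r$ of the fundamental group gives an invertible $M$-$M$-bimodule $\mathcal H$ of right dimension $r$. The exterior tensor product $\mathcal H\ot\overline{\mathcal H}$ is an invertible $(M\ovt M)$-bimodule of dimension $1$, so it comes from an automorphism of $M\ovt M$. Restrict it to $M\ot1$ on both sides. The result is a multiple of $\mathcal H$. By the description of the automorphisms, it is also a multiple either of the bimodule of an automorphism of $M$, or of the coarse bimodule. The coarse bimodule has no irreducible subbimodule. Hence $\mathcal H$ comes from an automorphism, and $r=1$.
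\end{proof}

\begin{remark}
Bi-exactness enters only through Lemma \ref{lem:dich}. So the theorems hold for any infinite self-similar group with property (T) that satisfies (b), (c), (d) and the conclusion of that lemma. Our argument needs an infinite property (T) subgroup, and it does not decide whether the Higman--Thompson groups $V_d$ themselves are W*-superrigid. The factors above are not solid, since they contain $L(V')\ovt L(V')$. We therefore leave open the question from \cite{BD26} of whether a non-amenable shift-similar group can yield a solid factor.
\end{remark}

\end{document}
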